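\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\IP}{\mathit{IP}}
\newcommand{\rIP}{\mathrm{IP}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
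\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\st}{st}

\title{Completion and assembly for invertible gapped quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Kitaev's $\Omega$-spectrum $\IP_*$ of invertible gapped quantum spin systems, in the model constructed by Kubota, determines the phases protected by an on-site or a crystallographic symmetry. There are two main results. First, for every compact Lie group $G$ and every dimension $d$, the SPT index $\pi_0(\IP_d^G)\to[BG,\IP_d]$ is an isomorphism. This is the generalized cohomology hypothesis, and we prove it also for fermions and for antiunitary symmetries. Second, for every crystallographic group, the assembly map is an isomorphism. Kubota proved that it is split injective and conjectured that it is bijective. Both results come from a completion theorem, which we prove by coupling a system to a quantum superposition of slowly varying fields.
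\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kitaev \cite{Kit} predicted that the spaces $\IP_d$ of $d$-dimensional invertible gapped systems form an $\Omega$-spectrum, and that this one spectrum governs the phases protected by a symmetry. For an on-site symmetry $G$, the phases should correspond to homotopy classes of maps $BG\to\IP_d$. Xiong \cite{Xio} called this the \emph{generalized cohomology hypothesis}; see also \cite{GJF}. For a spatial symmetry, the corresponding prediction is the \emph{crystalline equivalence principle} \cite{TE,FH}. The mathematical results closest to ours are the following.
\begin{enumerate}
\item Kubota \cite{Kub} constructed the spectrum, its equivariant versions, and a comparison map for each kind of symmetry. He proved that the on-site map is bijective for $d\le1$ and announced split surjectivity for bosons in $d=2$. He proved that the spatial map is split injective.
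\item Complete invariants of symmetry-protected topological (SPT) phases of spin chains are due to Ogata \cite{Oga1}, Kapustin--Sopenko--Yang \cite{KSY} and Carvalho--De Roeck--Jappens \cite{CDJ}. In $d=2$, invariants were defined by Ogata \cite{Oga2} and Sopenko \cite{Sop}, and with translation symmetry by Jappens \cite{Jap}. Bols--De Roeck--De Wilde--Carvalho \cite{BDDC} proved completeness in $d=2$ for finite groups and states having a symmetric entangler. They record the general case as open.
\item Algebraic models of the spectrum were proposed by Czajka--Geiko--Thorngren \cite{CGT} and Jones--Sopenko--Thorngren \cite{JST}.
\end{enumerate}
We prove that both of Kubota's comparison maps are bijective in all dimensions. We use his definitions throughout, with all finite dimensional internal degrees of freedom allowed.

\subsection{The generalized cohomology hypothesis}
Let $G$ be a compact Lie group, and let $\phi\colon G\to\bZ/2$ specify the elements acting antiunitarily. The SPT index of \cite[\S4.4]{Kub} regards a $G$-equivariant family of systems over $\mathcal M$ as a family over $\mathcal M\times EG$, and then passes to the quotient.

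\begin{introthm}\label{thm:1}
For every $(G,\phi)$, every $d\ge0$ and every $G$-manifold $\mathcal M$, the SPT index
\[
\mathrm{Ind}^d_{G,\phi,\mathcal M}\colon{}^\phi\rIP^d_G(\mathcal M)\to{}^\phi\rIP^d(\mathcal M\times_GEG)
\]
is an isomorphism. The same holds for fermionic systems. In particular, $\pi_0(\IP^G_d)\cong[BG,\IP_d]$ when $\phi$ is trivial.
\end{introthm}

For example, the group of two-dimensional bosonic SPT phases is exactly $\mathrm H^4(BG;\bZ_\phi)$ (Corollary \ref{cor:SPT}).

The proof starts from a construction used in physics \cite{CGLW,GJF}. Given a family of systems over $EG$, one lets the parameter vary slowly in space, and then restores the symmetry by summing over such fields. To make this into a proof we must solve four problems.

\smallskip\noindent\emph{(1) The spectral gap.}
A slowly modulated Hamiltonian is not known to remain gapped. We therefore represent a phase by a \emph{loop}, that is, a time evolution in one more dimension which returns the product state to itself. A modulated loop is an approximate loop, and approximate loops have a canonical correction (Proposition \ref{prp:corr}).

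\smallskip\noindent\emph{(2) The choice of fields.}
The superposition of fields must be invariant and in the trivial phase. Each field must nevertheless vary slowly, even when a translation acts nontrivially on the target. We use a trivial state supported exactly on proper colourings of the lattice (Lemma \ref{lem:colour}).

\smallskip\noindent\emph{(3) Berry phases.}
Different fields acquire different phases along the loop. We show that these come from an invariant local generator, so that they can be undone.

\smallskip\noindent\emph{(4) Virtual directions.}
The lattices of \cite{Kub} may extend into arbitrarily many auxiliary dimensions, whereas the target of our fields must be highly connected compared with the total dimension. We prove that every loop is homotopic to one without virtual directions (Proposition \ref{prp:flat}).

\subsection{Spatial symmetry and the assembly map}
Let $\Gamma$ be a crystallographic group acting on a Euclidean space $\bE$. The group $\rIP^\Gamma_0(\bE)$ consists of the phases of $\Gamma$-invariant bosonic systems on $\bE$. The group $\rIP^\Gamma_{\mathrm{loc},n}(\bE)$ is the equivariant homology of $\bE$, which can be computed by a spectral sequence \cite[\S7]{Kub}.

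\begin{introthm}\label{thm:2}
For every crystallographic group $\Gamma$ and every $n\in\bZ$, the assembly map
\[
\mu_\Gamma\colon\rIP^\Gamma_{\mathrm{loc},n}(\bE)\to\rIP^\Gamma_n(\bE)
\]
is an isomorphism. So is the map from $\rIP^\Gamma_n(\bE)$ to the corresponding group of equivariant families over $E\Gamma$.
\end{introthm}

The first assertion improves the split injectivity of \cite[Theorem 3]{Kub} and proves the conjecture of \cite[\S7.4]{Kub} for crystallographic groups. The second is the crystalline equivalence principle. We show that a class in the complementary summand dies on a sufficiently sparse subgroup of translations, and that it is then annihilated by a power of the index. This strategy is borrowed from Farrell--Hsiang \cite{FHs}.

\subsection{Scope and plan of the paper}
Our equivalence relation is that of \cite{Kub}. Interactions have tails, homotopies may use virtual directions, and a symmetric invertible system comes with a symmetric inverse. Thus we do not settle the version of the two-dimensional problem posed in \cite{BDDC}, which uses finite depth circuits on $\bZ^2$. Nor do we compute the groups $\pi_0(\IP_d)$ for $d\ge2$.

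Section \ref{sec:analysis} contains the analysis. Section \ref{sec:loops} develops the homotopy theory of loops and relates it to $\IP_*$. Section \ref{sec:sup} constructs the superposition. Theorems \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{sec:completion} and \ref{sec:assembly}. Apart from Lieb--Robinson estimates, the proofs of the two theorems use three results of \cite{Kub}, stated below as (K1)--(K3).

\subsection*{Notation}
We write $I=[0,1]$ and $B_r(x)$ for a closed ball. The symbol $\boxtimes$ denotes stacking of systems. Paths are made constant near their ends, by a fixed reparametrization, before they are concatenated.

\section{Analysis of approximate loops}\label{sec:analysis}

This section shows that an evolution which nearly preserves a product state can be corrected to one that preserves it exactly.

\subsection{Lattices and interactions}
We treat two kinds of symmetry together.
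\begin{itemize}
\item[(O)] $\Gamma=G$ is a compact Lie group equipped with $\phi$, and $\bE$ is a point. The system is bosonic or fermionic.
\item[(S)] $\Gamma$ is a crystallographic group acting on $\bE$, with translation subgroup $N$. The system is bosonic.
\end{itemize}
The physical space is $X=\bE\times\bR^k$, with trivial action on $\bR^k$. A virtual space $\bV$ is a finite sum of trivial representations in case (O), and of copies of $\bR[\Gamma/N]$ in case (S).

\begin{defn}
A \emph{lattice} is a countable $\Gamma$-set $\Lambda$ with an equivariant map $x\mapsto(e(x),z(x),v(x))\in\bE\times\bR^k\times\bV$ having boundedly many sites over each unit ball. Each site carries a Hilbert space $\cH_x$ and a unit vector $\Omega_x$, and $\Gamma$ acts on these data. In case (O), $G$ fixes every site. The lattice is \emph{admissible} if $|v(x)|\le m(1+|z(x)|)$ for some $m$, and \emph{flat} if $v=0$.
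\end{defn}

The spaces $\cH_x$ are finite dimensional, except temporarily in Section \ref{subsec:proof}. For fermions they are graded, the vectors $\Omega_x$ are even, tensor products are graded, and all terms of interactions are even.

Let $\cA$ be the quasi-local algebra, and let $\omega_0$ be the product state of the $\Omega_x$, with GNS vector $\Omega$. Put
\[
q_x=1-|\Omega_x\rangle\langle\Omega_x|,\qquad P_Z=\prod_{y\in Z}(1-q_y),\qquad E_Z=\id_Z\otimes\omega_0|_{\Lambda\setminus Z},\qquad E^x=E_{\Lambda\setminus\{x\}}.
\]
The $E_Z$ are commuting contractions, and $E_Z(a)\Omega$ is the orthogonal projection of $a\Omega$ onto the vectors with no excitation outside $Z$. Put $\Delta_{x,0}=E_{B_0(x)}$ and $\Delta_{x,r}=E_{B_r(x)}-E_{B_{r-1}(x)}$ for integers $r\ge1$.

An \emph{interaction} is a family $h=(h_x)_{x\in\Lambda}$ in $\cA$ for which the seminorms
\[
\sup_x\Big(\|h_x\|+\sup_re^{r^\mu}\|h_x-E_{B_r(x)}h_x\|\Big),\qquad 0<\mu<1,
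\]
are finite. They are equivalent to the seminorms of \cite[\S2.2]{Kub}, and they define smoothness of families. We put $|h|=\sup_x\|h_x\|$ and $\ad h=[h,\cdot\,]=\sum_x[h_x,\cdot\,]$. Automorphisms act on interactions term by term.

A set of interactions, possibly on different lattices, is \emph{bounded} if each seminorm, the ambient dimension, and the number of sites over a unit ball are bounded on it. Constants $C$ depend only on the bounded sets under discussion. A \emph{generator} is a smooth map from $I$ to the skew-adjoint interactions. A set of generators is bounded if the set of their values is.

We use the following standard consequences of the Lieb--Robinson bound; see \cite[\S\S3, 6]{NSY}, \cite{BMNS} and, for these seminorms, \cite[\S\S2.3, 2.6]{Kub}. The constants do not depend on the $\cH_x$, which in \cite{NSY} may be infinite dimensional.

\smallskip\noindent(A1) A generator $h$ has an evolution $\alpha^h_t$, with $\alpha_0^h=\id$ and $\partial_t\alpha^h_t=\ad h(t)\circ\alpha^h_t$. We write $\alpha^h=\alpha^h_1$. Evolutions of a bounded set of generators, and their inverses, carry bounded sets of interactions to bounded sets. They depend smoothly on parameters. The derivatives are given by Duhamel's formula, and are bounded in terms of those of the data. In particular, if $h,h'$ and an interaction $a$ range over bounded sets, then
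\begin{equation}\label{eq:local}
\|\alpha^h(a_x)-\alpha^{h'}(a_x)\|\le C\sum_y\min\Big\{\sup_t\|h_y(t)-h'_y(t)\|,\ e^{-\sqrt{d(x,y)}}\Big\},
\end{equation}
and likewise for the inverses.

\smallskip\noindent(A2) Fix the even filter function $w$ of \cite{BMNS} for the gap $1/2$. For self-adjoint interactions $\sK,\sV$, the \emph{spectral flow} of the path $\sK+\lambda\sV$ is the generator
\[
g_x(\lambda)=i\int_\bR w(t)\int_0^te^{it'\ad(\sK+\lambda\sV)}(\sV_x)\,dt'\,dt,\qquad\lambda\in I.
\]
It is bounded on bounded sets and smooth in the same sense, and $\|g_x\|\le C\|\sV_x\|$. It commutes with unitary and antiunitary symmetries. On a finite lattice its evolution transports the ground state, as long as the lowest eigenvalue is simple and the gap is at least $1/2$.

\subsection{Stability of the product state}
A \emph{ground state} of $\sK$ is a state $\omega$ with $\omega(a^*[\sK,a])\ge0$ for all local $a$. It satisfies $\omega\circ\ad\sK=0$. If all $\sK_x\ge0$ and $\omega(\sK_x)=0$, then $\omega$ is a ground state.

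The next lemma is a version of a well-known theorem \cite{Yar,BHM}, \cite[Appendix B]{Kub}. We include the usual spectral flow argument because we also need uniqueness.

\begin{lem}\label{lem:stab}
For every bounded set of self-adjoint interactions there is $\varepsilon>0$ with the following property. Let $\sV$ belong to the set, with $|\sV|\le\varepsilon$, and let $\beta_\lambda$ be the evolution of the spectral flow of $q+\lambda\sV$. Then $\omega_0\circ\beta_1^{-1}$ is the only ground state of $q+\sV$.
\end{lem}

\begin{proof}
For $\lambda\in I$ put $\sW=\beta_\lambda^{-1}(q+\lambda\sV)-q$ and $\sD_x=\sum_y(\sW_y-E^x\sW_y)$. By (A1) and (A2), $\sW$ stays in a bounded set and $|\sW|\to0$ as $|\sV|\to0$. The $y$-th summand of $\sD_x$ has norm at most $C_\mu\min\{|\sW|,e^{-d(x,y)^\mu}\}$ for each $\mu<1$, so the same two statements hold for $\sD$. Put $d_r=\sup_x\|\Delta_{x,r}\sD_x\|$. For small $\varepsilon$ we have
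\[
\sum_rd_r\sup_x\#B_r(x)\le\tfrac14.
\]

Suppose that $\omega_0\circ\ad\sW=0$. For local $b$ we have $\omega_0(b[\sW,q_x])=\omega_0([\sW,bq_x])-\omega_0([\sW,b]q_x)=0$. Hence $\sD_x\Omega=-[\sW,q_x]\Omega=0$. A self-adjoint operator $a$ supported in $B_r(x)$ and killing $\Omega$ satisfies $\pm a\le\|a\|(1-P_{B_r(x)})$. Applying this to $E_Z\Delta_{x,r}\sD_x$ gives, for every $Z$,
\begin{equation}\label{eq:rel}
\pm E_Z\sD_x\le\sum_rd_r\sum_{y\in B_r(x)}q_y.
\end{equation}

First let $\Lambda=\{x_1,\dots,x_n\}$ be finite. If the gap of $q+\lambda'\sV$ is at least $1/2$ for all $\lambda'\le\lambda$, then $\Omega$ is an eigenvector of $q+\sW$, and so \eqref{eq:rel} holds. By telescoping,
\[
\sum_x\big(\sW_x-\omega_0(\sW_x)\big)=\sum_iE^{x_1}\cdots E^{x_{i-1}}\sD_{x_i}\ge-\tfrac14\sum_yq_y.
\]
The gap at $\lambda$ is therefore at least $3/4$. By continuity it is at least $1/2$ on all of $I$.

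For general $\Lambda$, apply this to $(E_Z\sV_x)_{x\in Z}$ with $Z$ finite. As $Z$ exhausts $\Lambda$, the spectral flows and their evolutions converge, by \eqref{eq:local} and dominated convergence. Thus $\omega_0\circ\beta_1^{-1}$ is a ground state of $q+\sV$. Equivalently, $\omega_0$ is a ground state of $q+\sW$ for $\lambda=1$, so \eqref{eq:rel} holds again.

Let $\omega$ be any ground state of $q+\sW$. Put $a_j=|\Omega_x\rangle\langle\xi_j|$ for a homogeneous orthonormal basis $(\xi_j)$ of $\cH_x$. Then $\sum_ja_j^*ba_j=E^xb$ for even $b$, whence
\[
0\le\sum_j\omega(a_j^*[q+\sW,a_j])=-\omega(q_x)-\omega(\sD_x).
\]
By \eqref{eq:rel}, $\omega(q_x)\le\frac14\sup_y\omega(q_y)$ for all $x$. So $\omega(q_x)=0$ for all $x$, that is, $\omega=\omega_0$.
\end{proof}

\subsection{Correction of approximate loops}
A generator $h$ is a \emph{loop} if $\omega_0\circ\alpha^h=\omega_0$. This is equivalent to the vanishing of
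\[
\eta(h)=\sup_x\omega_0(\alpha^h(q_x)).
\]
We write $h*g$ for the generator that runs $h$ and then $g$, so that $\alpha^{h*g}=\alpha^g\circ\alpha^h$.

\begin{prp}\label{prp:corr}
To each generator $h$ one can assign a generator $g(h)$, smoothly and equivariantly, so that the following hold on each bounded set.
\begin{enumerate}
\item The generators $g(h)$ form a bounded set, and $\|g(h)_x\|\le C\,\omega_0(\alpha^h(q_x))^{1/4}$. In particular $g(h)=0$ if $h$ is a loop.
\item There is $\varepsilon>0$ such that $h*g(h)$ is a loop whenever $\eta(h)\le\varepsilon$.
\end{enumerate}
\end{prp}

\begin{proof}
The operators $\sK_x=\alpha^h(q_x)$ are projections. Put
\begin{equation}\label{eq:corr}
b_x=\sum_r\Delta_{x,r}(\sK_x)P_{B_r(x)},\qquad\sV_x=(\sK_x-b_x)^*(\sK_x-b_x)-\sK_x,
\end{equation}
and let $g(h)$ be the spectral flow of $\sK+\lambda\sV$. The interaction $b$ stays in a bounded set. The $r$-th summand of $b_x$ has norm $\|\Delta_{x,r}(\sK_x)\Omega\|$, which is at most $\min\{\|\sK_x\Omega\|,Ce^{-\sqrt r}\}$. Taking the geometric mean and summing gives $\|b_x\|\le C\omega_0(\sK_x)^{1/4}$. With (A2), this proves (1).

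Since $b_x\Omega=\sK_x\Omega$, the positive operators $\sK_x+\sV_x$ kill $\Omega$. So $\omega_0$ is a ground state of $\sK+\sV$. The path $\sK+\lambda\sV$ is the image under $\alpha^h$ of $q+\lambda(\alpha^h)^{-1}\sV$. If $\eta(h)$ is small, Lemma \ref{lem:stab} shows that the only ground state of $\sK+\sV$ is $\omega_0\circ(\alpha^h)^{-1}\circ(\alpha^{g(h)})^{-1}$. This proves (2).
\end{proof}

\section{Homotopy theory of loops}\label{sec:loops}

Let $\Gamma_0$ be a normal subgroup of $\Gamma$, trivial in case (O) and of finite index in $N$ in case (S). Put $K=\Gamma/\Gamma_0$. From now on $P$ is a compact $K$-manifold, possibly with corners, and $A\subset P$ is a closed invariant subset.

\subsection{Elementary homotopies}

\begin{defn}
Let $L^k_\Gamma[P,A]$ be the set of homotopy classes of smooth $\Gamma$-equivariant families of loops, parametrized by $P$ and vanishing near $A$, on admissible lattices over $\bE\times\bR^k$. Adding sites, on which the loop is extended by zero, does not change the class.
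\end{defn}

We call a construction on families \emph{pointwise} if, once its auxiliary constants are fixed, its value at $p$ depends only on $h(p)$ and is zero when $h(p)=0$. Put $\check h(t)=-h(1-t)$, so that $\alpha^{\check h}=(\alpha^h)^{-1}$.

\begin{lem}\label{lem:elem}
There are pointwise equivariant homotopies which
\begin{enumerate}
\item reparametrize time, and in particular join $h*0$ to $h$;
\item move the sites equivariantly by a bounded distance, or merge coincident sites;
\item join $h\boxtimes\check h\boxtimes0$ to $0$ on three copies of the lattice of $h$.
\end{enumerate}
\end{lem}

\begin{proof}
Reparametrizations form a convex set, which gives (1).

The cyclic permutation $\sigma$ of three copies of $\cH_x$ equals $\exp\big(\frac{2\pi}{3\sqrt3}(\sigma-\sigma^{-1})\big)$. The exponent is even, invariant, and kills $\Omega_x^{\otimes3}$. Conjugation by the resulting path of unitaries, at all $x$ simultaneously, moves a loop from one copy to the next through loops. The copies may lie a bounded distance apart, and one of them may consist of merged sites. A term can be reindexed by a nearby site through linear interpolation. This gives (2).

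For (3), reparametrize the two factors so that $h$ runs before $\check h$. Move $\check h$ to the first copy as above. Then contract along the loops $(\lambda h)*(\lambda\check h)$, $\lambda\in I$.
\end{proof}

\subsection{Textures and cuts}
An \emph{asymptotic loop} is a sequence $h^n$ of families of generators whose values form a bounded set, and such that $\eta(h^n)\to0$ uniformly in the parameters.

\begin{rmk}\label{rmk:local}
By \eqref{eq:local}, this is a local condition. It holds for a bounded sequence if, for each fixed $r$, the terms of $h^n$ in any ball of radius $r$ differ by $o(1)$, uniformly, from those of a loop taken from a fixed bounded set. That loop may depend on the ball, and the lattices may be enlarged for the comparison.

For example, let $H$ be a smooth family of loops over a compact manifold $Q$, and let $\varphi_n\colon\Lambda\to Q$ have Lipschitz constants tending to $0$. Then the \emph{textures} $(H_x(\varphi_n(x)))_x$ form an asymptotic loop. Again by \eqref{eq:local}, a bounded perturbation of an asymptotic loop with $|\cdot|\to0$ is an asymptotic loop.
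\end{rmk}

The \emph{cut} of $h$ along disjoint subsets $Z_i\subset\Lambda$ has the terms $E_{Z_i}h_x$ for $x\in Z_i$, and zero for the remaining $x$.

\begin{lem}\label{lem:cut}
Let $h^n_\lambda$, $\lambda\in I$, be an asymptotic loop consisting of smooth equivariant families on lattices $\Lambda_n$. Assume that $h^n_0$ consists of loops. Assume also that cutting along subsets $Z_{n,i}$, which are permuted by $\Gamma$, changes $h_1^n$ by $o(1)$ in $|\cdot|$. Then, for large $n$, the family $h^n_0$ is equivariantly homotopic to a stack of loops on the $Z_{n,i}$. The construction is pointwise.
\end{lem}

\begin{proof}
Prolong the path $h^n_\lambda$ by the segment from $h^n_1$ to its cut $h'$. Then prolong it by $h'*\lambda g'$, $\lambda\in I$, where $g'$ is the correction of Proposition \ref{prp:corr} formed on each $Z_{n,i}$ separately. The whole path is an asymptotic loop. For large $n$ it ends in a stack of loops. Apply Proposition \ref{prp:corr} to the whole path. The correction vanishes at both ends.
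\end{proof}

\subsection{Comparison with the IP spectrum}
A gapped Hamiltonian in \cite{Kub} is a self-adjoint interaction $\sH$ with a ground state $\omega$ such that $\omega(a^*[\sH,a])\ge\omega(a^*a)$ whenever $\omega(a)=0$. The base point is $(2q,\omega_0)$. We quote two results.

\smallskip\noindent(K1) \cite[\S\S3.1, 3.2, 4.4, 7.1]{Kub}. The $\Gamma_0$-invariant invertible gapped Hamiltonians on $\bE\times\bR^k$, $k\ge0$, form a naive $K$-equivariant $\Omega$-spectrum. Denote its cohomology theory on $K$-CW-pairs by $\cE^*_\Gamma$. Then $\cE^*_\Gamma(K)=\cE^*_{\Gamma_0}(\pt)$. The group $\cE^{k-1}_\Gamma(P,A)$ consists of the smooth homotopy classes of equivariant families of based loops of gapped Hamiltonians on $\bE\times\bR^k$, trivial near $A$. (No inverse has to be recorded, since the reversed loop is an equivariant inverse.)

\smallskip\noindent(K2) \cite[\S2.3]{Kub}, after \cite{MO}. A smooth family of paths $(\sH(t),\omega_t)$ of gapped Hamiltonians starting at the base point has an adiabatic generator $h$. It is smooth and equivariant, and satisfies $\omega_t=\omega_0\circ(\alpha^h_t)^{-1}$ and $\|h_x(t)\|\le C\|\partial_t\sH_x(t)\|$.

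\smallskip
In the notation of the introduction, $\cE^d_\Gamma={}^\phi\rIP^d_G$ in case (O), and $\cE^{-n}_\Gamma(\pt)=\rIP^\Gamma_n(\bE)$ in case (S). Degrees below $-1$ are reached by multiplying $(P,A)$ with copies of $(I,\partial I)$.

\begin{prp}\label{prp:compare}
There is a natural pointed bijection $L^k_\Gamma[P,A]\cong\cE^{k-1}_\Gamma(P,A)$.
\end{prp}

\begin{proof}
Send a loop $h$ to the path $\alpha_t^h(2q)$, followed by the segment from $\alpha^h(2q)$ to $2q$. The segment is gapped, because the gap inequality for the fixed state $\omega_0$ is convex in the Hamiltonian. In the other direction use (K2). Both composites preserve the path of states up to reparametrization. The Hamiltonians with a given path of gapped ground states form a convex set. So do the generators of a given path of states, since the equation $\partial_t\omega_t=-\omega_t\circ\ad h(t)$ is linear in $h$. Hence the two maps are mutually inverse up to homotopy.

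In case (O), admissibility is the linear properness required in \cite{Kub}. In case (S), that paper allows any invariant lattice. It requires instead that $\sH_x-2q_x$ and its derivatives decay faster than every $e^{-r^\mu}$ in the distance $r$ from a linearly proper subset. By equivariance and cocompactness, this means decay in $(|v(x)|-m(1+|z(x)|))_+$ for some $m$. By interpolation it suffices to check the decay without derivatives.

Impose the same decay on $h_x$. It is preserved by the two maps above and by corrections, by \eqref{eq:local}, (K2) and Proposition \ref{prp:corr}(1). Cutting along the single set $\{|v|\le n(1+|z|)\}$ changes such a loop by $o(1)$. For large $n$ it does not change a loop that already lies on an admissible lattice. Lemma \ref{lem:cut}, applied to families and to homotopies, shows that the two support conditions give the same homotopy classes.
\end{proof}

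\subsection{Removing the virtual directions}
The following argument resembles the torus trick \cite{Has}. We replace a loop by infinitely many copies of a bounded slab of it and of its inverse.

\begin{prp}\label{prp:flat}
Every family representing a class in $L^k_\Gamma[P,A]$ is joined, by a pointwise equivariant homotopy, to a family on a flat lattice.
\end{prp}

\begin{proof}
Let $h$ be the family and $\Lambda$ its lattice. We first define the truncated Kitaev pump of \cite[\S4.1]{Kub} for loops. It is a path $F(\sigma)$, $\sigma\in[-1,1]$, of loops on $\Lambda\times\frac12\bZ$, whose sheets we index by $i$. The loop $F(0)$ is $h$ on the sheet $0$. As $\sigma$ increases, use Lemma \ref{lem:elem}(3) to create $\check h\boxtimes h$ on the pairs of sheets $(1,2),(3,4),\dots$, and then to remove the pairs $(0,1),(2,3),\dots$. The half-integer sheets serve as third copies. For $\sigma\le0$ take the mirror image. Thus $F(\pm1)=0$, and $F(\sigma)$ involves only the sheets $\pm i\ge0$ when $\pm\sigma\ge0$.

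\emph{Half-spaces.} Let $\mathbf e_j$ be the unit vector of the coordinate $z_j$, and suppose that $\Lambda\subset\{z_j\ge0\}$. Place $(x,i)$, for $i\ge0$, at $x+i\mathbf e_j$ with one new virtual coordinate $i$. This lattice is admissible, so $F|_{[0,1]}$ is a null-homotopy of $h$. The case $z_j\le0$ is symmetric. This is the Eilenberg swindle of \cite[\S4.3]{Kub}.

\emph{The inductive step.} Suppose that $|v|\le m(1+|z_j|+\dots+|z_k|)$ on $\Lambda$. We remove $|z_j|$ from this bound. Choose an odd Lipschitz function $\chi\colon\bR\to[-1,1]$ that is nonnegative on $[0,\infty)$, equals $1$ on $[1,2]$, and vanishes on $[3,\infty)$. Consider the textures of $F$ by the maps $(x,i)\mapsto\lambda\chi(z_j(x)/n)$, $\lambda\in I$. Cut them along
\[
\Lambda_n=\{(x,i): i=0\text{ or }|z_j(x)|\le4n\}.
\]
Terms with $|z_j|\ge3n$ involve only the sheet $0$, and the other terms are at distance at least $n$ from the complement of $\Lambda_n$. So the cut changes the textures by $o(1)$, and we obtain an asymptotic loop on $\Lambda_n$ which equals $h$ at $\lambda=0$.

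At $\lambda=1$ the terms with $n\le|z_j|\le2n$ vanish. Hence Lemma \ref{lem:cut} applies to the three subsets of $\Lambda_n$ given by
\[
Z_-=\{z_j<-\tfrac{3n}2,\ i\le0\},\qquad Z_0=\{|z_j|\le\tfrac{3n}2\},\qquad Z_+=\{z_j>\tfrac{3n}2,\ i\ge0\}.
\]
For a fixed large $n$ it gives a homotopy $h\simeq h_-\boxtimes h_0\boxtimes h_+$.

Now place $(x,i)\in\Lambda_n$ at $x+i\mathbf e_j$, without a new virtual coordinate. This map is Lipschitz, and its image is an admissible lattice because $|z_j(x)|\le4n$ off the sheet $0$. So it carries the homotopy to a homotopy of loops on an admissible lattice. The images of $Z_\pm$ lie in half-spaces, so $h_\pm$ are null-homotopic. On the image of $Z_0$ we have $|v|\le m'(1+|z_{j+1}|+\dots+|z_k|)$ for some $m'$.

After $k$ steps $v$ is bounded, and Lemma \ref{lem:elem}(2) makes it zero. Every step was pointwise and equivariant.
\end{proof}

\section{Superposition of textures}\label{sec:sup}

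Embed $K$ in a unitary group $U=U(\kappa)$, and write $\bar\gamma\in U$ for the image of $\gamma\in\Gamma$. The Stiefel manifold
\[
M_n=\Big\{(A_1,\dots,A_n)\in\mathrm{Mat}_\kappa(\bC)^n:\sum_jA_jA_j^*=1\Big\}
\]
is $2\kappa(n-1)$-connected, and $K$ acts freely on it by left multiplication. Put $J=9^{\dim X}$ and $M=M_{J+1}$. This section proves the following theorem.

\begin{thm}\label{thm:inj}
For every $(P,A)$, the pull-back $L^k_\Gamma[P,A]\to L^k_\Gamma[M\times P,M\times A]$ has trivial kernel.
\end{thm}

\subsection{A trivial state supported on colourings}
A colouring $\Lambda\to\{1,\dots,\nu\}$ is \emph{$R$-proper} if distinct sites at distance at most $R$ have distinct colours. Put $\bC^\nu$ at each site, with the uniform superposition of the colours as its distinguished vector. The group acts by permuting sites, and by complex conjugation for antiunitary elements.

The next lemma plays the role of the Rokhlin lemma in ergodic theory. The Hamiltonian in its proof is the usual parent Hamiltonian of a classical Gibbs measure; compare \cite{VWPC}.

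\begin{lem}\label{lem:colour}
Given $\Lambda$ and $R$, for all large $\nu$ there is an invariant generator whose evolution $\beta$ has the property that $\omega_0\circ\beta^{-1}$ is supported on $R$-proper colourings.
\end{lem}

\begin{proof}
Let $b$ bound the number of sites in a ball of radius $R$. Let $\Pi_y$ be the projection which, controlled by the colours of the other sites of $B_R(y)$, projects the site $y$ onto the uniform superposition of the colours that they do not use. Then $\sV_y=1-\Pi_y-q_y$ has range $R$ and norm at most $\sqrt{b/\nu}$. So Lemma \ref{lem:stab} applies for large $\nu$, and the spectral flow is invariant.

The uniform superposition of the proper colourings of a finite set $Z$ is fixed by $\Pi_y$ whenever $B_R(y)\subset Z$. A weak$^*$ limit point of these states is supported on proper colourings and is a ground state of $(1-\Pi_y)_y$. By uniqueness it equals $\omega_0\circ\beta^{-1}$.
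\end{proof}

\subsection{From colourings to fields}
Put $S=\{1,\dots,\nu\}\times U$. A configuration $s\in S^\Lambda$ consists of a colouring and of labels $u_y\in U$. An element $\gamma$ permutes the sites and multiplies the labels by $\bar\gamma$ on the left. Given $L>0$, we call $s$ \emph{proper} if its colouring is $4L$-proper.

\begin{lem}\label{lem:field}
Let $\Lambda$ be flat. To each proper $s$ one can assign a map $\varphi_s\colon\Lambda\to M_J$ such that
\begin{enumerate}
\item $\varphi_{\gamma s}(\gamma x)=\bar\gamma\varphi_s(x)$;
\item $\varphi_s$ is $C/L$-Lipschitz, where $C$ depends only on $\dim X$ and $\kappa$;
\item for some $R'=R'(L,\nu)$, the value $\varphi_s(x)$ depends only on $s|_{B_{R'}(x)}$, is defined whenever this restriction is proper, and is smooth in the labels with bounds independent of $x$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the greedy algorithm of distributed computing \cite{Lin}. Run through the colours in order, and select a site if no site selected earlier is at distance less than $L$. The set $Y$ of selected sites is $L$-separated, and every site is within $L$ of $Y$. By comparison of volumes, a ball of radius $4L$ contains at most $J$ points of $Y$.

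Run through the colours again. Give each $y\in Y$ the least type in $\{1,\dots,J\}$ not yet given to a point of $Y\cap B_{4L}(y)$. Put
\[
A_j(x)=\sum_{y\in Y\text{ of type }j}\max\{0,\,2-d(x,y)/L\}\,u_y.
\]
Each sum has at most one nonzero term. Hence $\sum_jA_j(x)A_j(x)^*=a(x)^2\cdot1$ for a scalar $a(x)\ge1$. Define $\varphi_s(x)=a(x)^{-1}(A_j(x))_j$.

Each $A_j$ is $2/L$-Lipschitz in operator norm, and radial normalization is Lipschitz away from the origin. This gives (2). The procedure is equivariant and has $2\nu$ rounds of range at most $4L$, which gives (1) and (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:inj}}\label{subsec:proof}
Let $h$ be a family over $P$, and let $H$ be a null-homotopy of its pull-back, parametrized by $M\times P\times I$. Apply Proposition \ref{prp:flat} to $H$. Since that construction is pointwise, we may assume that $H$ lies on a flat lattice $\Lambda$, at the cost of replacing $h$ by a homotopic family.

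We construct a smooth equivariant family of loops $r(H)$ over $P\times I$ with the following property: at every $p\in P\times I$ where $H(m,p)$ is independent of $m$, the loop $r(H)(p)$ is a fixed reparametrization of it. Then $r(H)$ is a null-homotopy of $h$ vanishing near $A$. All choices below are uniform in $p$, which we suppress.

\smallskip\noindent\emph{Step 1: controlled loops.}
Add to each site an ancilla $\bC^\nu\otimes L^2(U)$, whose distinguished vector is the constant function on $S$. In Steps 1 and 2, $\omega_0$ denotes the product state of the original sites. The total algebra contains the subalgebra $C(S^\Lambda,\cA)$, whose elements we call \emph{diagonal}.

For $\tau\in I$ and $u\in U$, define a diagonal generator by
\[
\hat h_x^{\tau,u}(s)=\begin{cases}
H_x\big(\cos(\frac{\pi\tau}2)\varphi_s(x),\ \sin(\frac{\pi\tau}2)u\big)&\text{if $s|_{B_{R'}(x)}$ is proper},\\[2pt]
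(1-\tau)\int_MH_x(m)\,dm+\tau H_x(0,u)&\text{otherwise}.
\end{cases}
\]
Here $dm$ is an invariant probability measure. For proper $s$, the generator $\hat h^{\tau,u}(s)$ is a texture of $H$ with Lipschitz constant at most $C/L$. These textures lie in a bounded set independent of $L,\nu,s,\tau,u$. By Remark \ref{rmk:local} and Proposition \ref{prp:corr}, we can fix $L$ so large that
\[
f^{\tau,u}(s)=\hat h^{\tau,u}(s)*g(\hat h^{\tau,u}(s))
\]
is a loop for every proper $s$. We then fix $\nu$ and $\beta$ as in Lemma \ref{lem:colour}, with $R=4L$. Let $\Psi$ be the image of the ancilla product state under $\beta$, which acts on the colours only. It is supported on proper configurations.

The formulas \eqref{eq:corr} and (A2), with $q$, $E$ and $P$ taken on the original sites, make sense for diagonal generators. They commute with evaluation at $s$. Hence $f^{\tau,u}$ is a diagonal generator on the total lattice, smooth in all parameters. Its seminorms depend on $L$ and $\nu$, but smallness was needed only for each fixed $s$.

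Note that $f^0:=f^{0,u}$ is independent of $u$ and equivariant. Also $f^{1,u}=H(0,u)*0$ is a loop acting on the original sites only.

\smallskip\noindent\emph{Step 2: removing the Berry phase.}
Let $\alpha^{\tau,u}$ be the evolution of $f^{\tau,u}$. For an original site $x$, the element $(\alpha^{\tau,u})^{-1}(q_x)$ is diagonal, and $\omega_0$ vanishes on its value at each proper $s$. So the evolved state vanishes on every such $q_x$, and therefore factorizes:
\[
(\Psi\otimes\omega_0)\circ(\alpha^{\tau,u})^{-1}=\Psi^{\tau,u}\otimes\omega_0.
\]
Here $\Psi^{1,u}=\Psi$, and $\Psi^0:=\Psi^{0,u}$ is independent of $u$.

By Duhamel's formula, $\partial_\tau\alpha^{\tau,u}=\ad a^{\tau,u}\circ\alpha^{\tau,u}$ for the diagonal interaction
\[
a_x^{\tau,u}=\int_0^1\alpha_1^{\tau,u}(\alpha_t^{\tau,u})^{-1}\big(\partial_\tau f_x^{\tau,u}(t)\big)\,dt.
\]
Put $\vartheta_x^{\tau,u}=(\id\otimes\omega_0)(a_x^{\tau,u})\in C(S^\Lambda)$. Evaluating on ancilla observables gives $\partial_\tau\Psi^{\tau,u}=-\Psi^{\tau,u}\circ\ad\vartheta^{\tau,u}$. Interactions with terms in $C(S^\Lambda)$ commute with each other. So, with $\theta^u=\int_0^1\vartheta^{\tau,u}d\tau$, we obtain
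\begin{equation}\label{eq:phase}
\Psi^0=\Psi\circ e^{\ad\theta^u}\qquad\text{for every }u\in U.
\end{equation}

The interaction $\theta^u$ is not equivariant, since $\gamma$ carries it to $\theta^{\bar\gamma u}$. Its Haar average $\theta=\int_U\theta^udu$ is equivariant. We claim that \eqref{eq:phase} also holds for $\theta$.

By \eqref{eq:phase}, $\Psi$ is invariant under $e^{\ad(\theta^u-\theta^{u'})}$ for all $u,u'$. Differentiating at $u=u'$ shows that $\Psi\circ\ad(\partial\theta^u)=0$ for every directional derivative $\partial$ on $U$. As $U$ is connected, integration gives $\Psi\circ\ad(\theta^u-\theta^{u'})=0$. Averaging over $u$ gives $\Psi\circ\ad(\theta-\theta^{u'})=0$. Thus $\Psi$ is invariant under $e^{\ad(\theta-\theta^{u'})}$, and $\Psi^0=\Psi\circ e^{\ad\theta}$ as claimed.

Regard $\theta$ as a generator constant in time. Then the evolution of $f^0*\theta$ preserves $\Psi\otimes\omega_0$. Consequently
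\[
\ell=\beta^{-1}(f^0*\theta)
\]
is an equivariant loop for the product state of the total lattice.

\smallskip\noindent\emph{Step 3: finite dimensional ancillas.}
Let $\Pi_n$ project each $L^2(U)$ onto the eigenspaces of the bi-invariant Laplacian with eigenvalue at most $n$. This finite dimensional subspace contains the constants, and is preserved by left translation and complex conjugation. Compression by $\Pi_n$ at every site is a contraction commuting with the maps $E_Z$. So the compressions $\ell^n$ of $\ell$ form a bounded sequence of equivariant generators. We show that it is an asymptotic loop.

The terms of $\ell$ are operator-valued functions of the labels. Each label $u_y$ is a smooth parameter in Steps 1 and 2, with bounds independent of $y$ and of the other labels. Hence these functions are Lipschitz in each label, with one constant.

Fix a site $x$ of the total lattice and put $Z=B_r(x)$. By \eqref{eq:local}, cutting $\ell$ and $\ell^n$ along $Z$ changes the expectation of the evolved $q_x$ by an amount that tends to $0$ as $r\to\infty$, uniformly in $x$ and $n$. After the cut, these expectations are $\|q_x\xi_1\|^2$ and $\|q_x\xi^n_1\|^2$, where
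\[
\partial_t\xi_t=\check\ell_Z(t)\xi_t,\qquad\partial_t\xi^n_t=\Pi_n\check\ell_Z(t)\Pi_n\xi_t^n,\qquad\xi_0=\xi_0^n=\Omega,
\]
and $\check\ell_Z$ is the sum of the terms of the cut of $\check\ell$.

The vector $\xi_t$ is a function of the labels in $Z$ with Lipschitz constant at most $C_r$. Therefore $\|(1-\Pi_n)\xi_t\|\le C_r'n^{-1/2}$. Moreover,
\[
\partial_t(\Pi_n\xi_t-\xi_t^n)=\Pi_n\check\ell_Z\Pi_n(\Pi_n\xi_t-\xi_t^n)+\Pi_n\check\ell_Z(1-\Pi_n)\xi_t.
\]
The first operator on the right is skew-adjoint, so $\|\xi_1-\xi_1^n\|\le C''_rn^{-1/2}$. Letting first $n$ and then $r$ tend to infinity gives $\eta(\ell^n)\to0$.

For a large $n$, put $r(H)=\ell^n*g(\ell^n)$. It is a smooth equivariant family of loops on a flat lattice with finite dimensional sites. If $H$ is independent of $m$ at some $p$, then $\hat h^{\tau,u}=H$ there. Both corrections and $\theta$ then vanish, while $\beta$ and $\Pi_n$ have no effect. Thus $r(H)=((H*0)*0)*0$ at $p$, as required.\qed

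\section{The completion theorem and SPT phases}\label{sec:completion}

Theorem \ref{thm:inj} holds for all pairs with one manifold $M$. This uniformity turns injectivity into bijectivity, and gives an analogue of the Atiyah--Segal completion theorem \cite{AS} in which no completion of the group is needed.

\begin{thm}\label{thm:completion}
For every $K$-CW-complex $Y$, the pull-back $\cE^*_\Gamma(Y)\to\cE^*_\Gamma(Y\times EK)$ is an isomorphism.
\end{thm}

\begin{proof}
By induction over cells and the Milnor sequence, it suffices to treat an orbit $Y$. Take $EK=\bigcup_nM_n$. Let $D_n\subset\mathrm{Mat}_\kappa(\bC)^n$ be the closed Euclidean ball of radius $\kappa+1$. It is equivariantly contractible and contains $M_n$ in its interior.

Fix a degree $j$, and let $M$ be the manifold that Theorem \ref{thm:inj} and Proposition \ref{prp:compare} provide for this degree. For $n'>n$, consider the maps
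\[
M\times Y\times(D_n,M_n)\to Y\times(D_n,M_n)\to Y\times(D_{n'},M_{n'}).
\]
The source is a free $K$-CW-pair of finite dimension, and the connectivity of $(D_{n'},M_{n'})$ tends to infinity with $n'$. For large $n'$, the composite can therefore be deformed equivariantly, as a map of pairs, into $Y\times M_{n'}$. So it induces zero on $\cE^j_\Gamma$.

The first map induces an injection, by Theorem \ref{thm:inj}. Hence the second induces zero. The inverse system $\cE_\Gamma^j(Y\times(D_n,M_n))$ thus has vanishing $\lim$ and $\lim^1$, for every $j$. The Milnor sequence gives $\cE^*_\Gamma(Y\times(\bigcup_nD_n,EK))=0$. Since $\bigcup_nD_n$ is equivariantly contractible, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By definition \cite[\S4.4]{Kub}, the SPT index is the pull-back of Theorem \ref{thm:completion} in case (O), followed by the isomorphism ${}^\phi\rIP_G^d(\mathcal M\times EG)\cong{}^\phi\rIP^d(\mathcal M\times_GEG)$.
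\end{proof}

Let $\mathrm{SPT}_d(G,\phi)$ be the group of bosonic $G$-invariant phases that become trivial when the symmetry is forgotten.

\begin{cor}\label{cor:SPT}
For every compact Lie group, $\mathrm{SPT}_2(G,\phi)\cong\mathrm H^4(BG;\bZ_\phi)$. If $G$ is connected, then $\mathrm{SPT}_3(G)\cong\mathrm H^5(BG;\bZ)$.
\end{cor}

\begin{proof}
By \cite[\S5.1]{Kub}, the identity component of $\IP_2$ is $K(\bZ,4)$, and time reversal acts on $\bZ$ by the sign. So the universal cover of the identity component of $\IP_3$ is $K(\bZ,5)$. If $G$ is connected, then $BG$ is simply connected. Now apply Theorem \ref{thm:1}.
\end{proof}

\begin{cor}\label{cor:torsion}
If $K$ is finite, then every element of the kernel of $\cE^j_\Gamma(\pt)\to\cE^j_{\Gamma_0}(\pt)$ is annihilated by a power of $\#K$.
\end{cor}

\begin{proof}
Identify $\cE^j_\Gamma(\pt)$ with $\cE^j_\Gamma(EK)$, using a model of $EK$ with $0$-skeleton $K$. Let $F^i$ be the kernel of restriction to the $(i-1)$-skeleton. The kernel in question is $F^1$. For $i\ge1$, the group $F^i/F^{i+1}$ is a subquotient of $\mathrm H^i(K;\cE^{j-i}_{\Gamma_0}(\pt))$, and so is annihilated by $\#K$. Finally $F^{\dim M+1}=0$, because $M$ maps equivariantly to the $(\dim M)$-skeleton and pull-back to $M$ is injective.
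\end{proof}

\section{The assembly map}\label{sec:assembly}

We are now in case (S), and we abbreviate $\cE^j_\Gamma(\pt)$ to $\cE^j_\Gamma$. The domain of $\mu_\Gamma$ is defined by invariant \emph{localization flows}. These are paths $\sH(s)$, $s\ge1$, of gapped Hamiltonians whose locality bounds hold uniformly for the metric multiplied by $s$. The map $\mu_\Gamma$ is evaluation at $s=1$.

Equivariant families may also be parametrized by the $\Gamma$-manifold $\bE$. This gives a cohomology theory $Y\mapsto\cE^*_\Gamma(\bE\times Y)$ on $K$-CW-complexes \cite[\S7.1]{Kub}, and a pull-back $\rho_\Gamma\colon\cE^j_\Gamma\to\cE^j_\Gamma(\bE)$. Kubota's split injectivity theorem is proved in the following form.

\smallskip\noindent(K3) \cite[\S7.3]{Kub}. For every crystallographic group, $\rho_\Gamma\circ\mu_\Gamma$ is an isomorphism in all degrees.

\smallskip
It therefore suffices to prove that $\rho_\Gamma$ is injective.

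\subsection{Restriction to a sparse subgroup}
Let $\Gamma=\bZ^m$ act by translations. After a linear change of coordinates, the action on $\bE=\bE'\times\bR$ is the standard one. Write $\Gamma=\Gamma'\times\bZ$, let $T$ generate the last factor, and put $\Gamma_n=\Gamma'\times n\bZ$.

Since $\bE\times\bR^k=\bE'\times\bR^{k+1}$, forgetting $T$ gives a map $\res'\colon\cE^j_\Gamma\to\cE^{j+1}_{\Gamma'}$. There is also the restriction $\res_n\colon\cE^j_\Gamma\to\cE^j_{\Gamma_n}$. Finally, placing a copy of a system on each hyperplane $\bE'\times\{in\}$, $i\in\bZ$, gives a map $\st_n\colon\cE^j_{\Gamma'}\to\cE^j_{\Gamma_n}$. The same stacking is defined for localization flows and commutes with evaluation at $s=1$. Hence
\begin{equation}\label{eq:stack}
\st_n(\operatorname{im}\mu_{\Gamma'})\subset\operatorname{im}\mu_{\Gamma_n}.
\end{equation}

\begin{lem}\label{lem:sparse}
If $\res'\xi=0$, then $\res_n\xi\in\operatorname{im}\st_n$ for all sufficiently large $n$.
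\end{lem}

\begin{proof}
Represent $\xi$ by a family $h$ of $\Gamma$-invariant loops on $\Lambda$, parametrized by a cube and vanishing near its boundary. Let $H(\sigma)$, $\sigma\in I$, be a $\Gamma'$-invariant homotopy from $h$ to $0$ on a lattice $\Lambda'\supset\Lambda$. Write $e_m$ for the last coordinate of $\bE$, and put
\[
S_n=\Lambda'\cap\{0\le e_m<n\},\qquad\Lambda_n=\bigsqcup_{i\in\bZ}T^{in}S_n\supset\Lambda.
\]
The lattices $\Lambda_n$ are admissible for $\Gamma_n$, and the number of sites over a unit ball is bounded independently of $n$.

Choose a Lipschitz function $\chi\colon I\to I$ that vanishes outside $[\frac18,\frac78]$ and equals $1$ on $[\frac38,\frac58]$. For $x\in S_n$ and $\lambda\in I$ put
\[
h^n_{\lambda,x}=E_{\Lambda\cup S_n}H_x\big(\lambda\chi(e_m(x)/n)\big),
\]
and extend this $T^n$-periodically. Within distance $n/8$ of the hyperplanes $e_m\in n\bZ$, these terms are those of $h$. Elsewhere the conditional expectation changes them by $o(1)$. So on each ball of fixed radius, $h^n_\lambda$ is $o(1)$-close to $h$ or to a translate of one of the loops $H(\sigma)$. By Remark \ref{rmk:local}, it is an asymptotic loop.

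We have $h^n_0=h$, and the terms of $h^n_1$ vanish within distance $n/8$ of the hyperplanes $e_m\in\frac n2+n\bZ$. Apply Lemma \ref{lem:cut}, for the group $\Gamma_n$, to the slabs between these hyperplanes. It shows that $h$ is homotopic to the stack of the $T^n$-translates of a loop on one slab. By Lemma \ref{lem:elem}(2), each slab can be collapsed onto its middle hyperplane.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
First let $\Gamma=\bZ^m$. We prove by induction on $m$ that $\rho_\Gamma$ is injective in all degrees. By (K3), $\rho_\Gamma$ and $\mu_\Gamma$ are then bijective. For $m=0$, the map $\rho_\Gamma$ is the identity.

Let $m\ge1$ and $\rho_\Gamma\xi=0$. Restrict the group to $\Gamma'$ and the parameter space to $\bE'$. This gives $\rho_{\Gamma'}\res'\xi=0$, so $\res'\xi=0$ by induction. Also by induction, $\mu_{\Gamma'}$ is surjective. Lemma \ref{lem:sparse} and \eqref{eq:stack} now give $\res_n\xi\in\operatorname{im}\mu_{\Gamma_n}$ for all large $n$.

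On the other hand $\rho_{\Gamma_n}\res_n\xi=0$, being the restriction of $\rho_\Gamma\xi$. By (K3) for $\Gamma_n$, we conclude that $\res_n\xi=0$. Corollary \ref{cor:torsion}, with $\Gamma_0=\Gamma_n$, shows that $\xi$ is annihilated by a power of $n$. The same holds for $n+1$, so $\xi=0$.

Now let $\Gamma$ be any crystallographic group, and take $\Gamma_0=N$. The map $\cE^*_\Gamma(Y)\to\cE^*_\Gamma(\bE\times Y)$ is a transformation of cohomology theories on $K$-CW-complexes. For $Y=K$ it is $\rho_N$, which is bijective. Hence it is bijective for every free $K$-CW-complex. With Theorem \ref{thm:completion} we obtain isomorphisms
\[
\cE^*_\Gamma(\pt)\xrightarrow{\ \cong\ }\cE^*_\Gamma(EK)\xrightarrow{\ \cong\ }\cE^*_\Gamma(\bE\times EK).
\]
The composite factors through $\rho_\Gamma$. So $\rho_\Gamma$ is injective, and $\mu_\Gamma$ is bijective by (K3). The space $\bE\times EK$ is contractible and $\Gamma$ acts freely on it, so it is a model of $E\Gamma$. This gives the second assertion.\qed

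\medskip
Combining Theorem \ref{thm:2} with the computation of the domain of $\mu_\Gamma$ in \cite[Theorem 3]{Kub} gives the following.

\begin{cor}
If $\Gamma$ is torsion-free, then $\rIP^\Gamma_n(\bE)\cong\rIP_n(\bE/\Gamma)$. In particular, the group of translation invariant invertible phases in dimension $d$ is
\[
\rIP_0^{\bZ^d}(\bR^d)\cong\bigoplus_{j=0}^d\pi_0(\IP_j)^{\oplus\binom dj}.
\]
\end{cor}

\end{document}
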